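\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\renewcommand{\algorithmicensure}{\textbf{Output:}}

\title{Rescaling Algorithms for Point Location in Hyperplane Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{point location problem}, we are given $n$ hyperplanes in $\R^d$
and must find the position of an unknown point relative to each of them, using
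sign queries to linear functions of the point. In the worst case,
$\Omega(d\log(n/d))$ queries are needed. This bound had been nearly matched
only by randomized algorithms; the best deterministic bound was
$\tilde O(d^2\log n)$. We give a deterministic linear decision tree of depth
$O(d\log^2d\cdot\log(2n/d))$ for arbitrary real hyperplanes. The algorithm
rescales a parallelepiped around the unknown point, and removes hyperplanes
according to the width of the parallelepiped along their normals.

An amortized analysis shows that the tree is nearly optimal for every
arrangement. If there are $N$ cells, then its depth is
$O(\log N\cdot\log^3d)$, whereas every tree has depth at least $\log_2N$. A
randomized variant that never errs saves a factor $\log d$ in both bounds.
\end{abstract}

\section{Introduction}

We consider a known set $H$ of $n$ vectors in $\R^d$ and an unknown point
$x\in\R^d$. A \emph{query} is a vector $q\in\R^d$ of our choice, and its answer
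is $\sign\ip qx\in\{-,0,+\}$. The \emph{point location problem} is
\begin{equation}\label{eq:PL}\tag{$PL$}
\text{find }\ \sign\ip hx\ \text{ for every } h\in H.
\end{equation}
Only the queries are counted. A deterministic algorithm in this model is a
\emph{linear decision tree}, and its cost is the depth of the tree.

Geometrically, the hyperplanes $h^\perp$ cut $\R^d$ into $N=N(H)$ open cells,
and \eqref{eq:PL} asks for the cell, or the lower dimensional face, that
contains $x$. In the dual picture, $H$ is a set of points and $x$ is the normal
of an unknown halfspace; then \eqref{eq:PL} asks for the labels of all points
from few membership queries. Sorting, $k$-SUM and Knapsack are special cases.

Take one point from each cell, avoiding all hyperplanes queried by a tree.
These points reach distinct leaves and never receive the answer $0$. Hence the
depth is at least $\log_2N$. For $n\ge 2d\ge4$ vectors in general position,
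this is $\Omega(d\log(n/d))$. The question addressed here is whether
deterministic trees can come close to this lower bound. We show that they can,
up to a factor polylogarithmic in $d$.

\paragraph{Previous work}
Meyer auf der Heide \cite{MadH} gave trees of polynomial depth for Knapsack,
with a bound that depends on the size of the coefficients. Meiser \cite{Meiser}
obtained $\mathrm{poly}(d)\log n$ for arbitrary hyperplanes by random sampling.
His method was refined by Cardinal, Iacono and Ooms \cite{CIO}, and by Ezra and
Sharir \cite{ES}, who reached $\tilde O(d^2\log n)$. Here $\tilde O$ hides
factors polylogarithmic in $d$. To our knowledge, no better deterministic bound
was known for general $H$.

Kane, Lovett and Moran \cite{KLM} used the inference dimension of \cite{KLMZ}
to get nearly optimal trees when the coefficients are small integers. In
\cite{KLM2} they treated real coefficients by means of Forster's transform, at
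a higher polynomial cost in $d$. The closest work to ours is by Hopkins, Kane,
Lovett and Moran \cite{HKLM}. They gave a randomized algorithm with
$\tilde O(d\log n)$ queries and bounded error, and a zero-error version with
$d^{1+o(1)}\log n$ expected queries. Their algorithm puts $H$ into isotropic
position and uses random queries to find the large coordinates of $x$. This
left a gap of about a factor $d$ for deterministic trees.

Bounds in terms of $\log N$ are known in two other settings. Fredman
\cite{Fredman} showed that the information bound for sorting $m$ items is tight
up to an additive $2m$. Grigoriev \cite{Grigoriev} showed that $O(\log N)$
queries suffice if one may test polynomials of unrestricted degree.

\paragraph{Our contributions}
Let $\beta=\beta(H)$ be the number of bases of $\R^d$ contained in $H$. We
solve \eqref{eq:PL} deterministically with
\[O(d+\log^2d\cdot\log\beta)\]
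queries (Theorem~\ref{thm:main}). Since $\beta\le\binom nd$, this is within a
factor $O(\log^2d)$ of the worst-case lower bound. We also show that
$\beta\le d!\,N^2$, so the same tree is within a factor $O(\log^3d)$ of the
optimum for every $H$. A zero-error randomized version needs a factor $\log d$
less. Table~\ref{tab} lists the bounds.

\begin{table}[htb]
\centering
\begin{tabular}{|l|l|}
\hline
\multicolumn{2}{|c|}{Deterministic trees}\\ \hline
Worst case & Every arrangement\\ \hline
$\mathrm{poly}(d)\log n$ \cite{Meiser} & \\
$\tilde O(d^2\log n)$ \cite{ES} & \\
$O(d\log^2d\cdot\log(2n/d))$ this paper & $O(\log N\cdot\log^3d)$ this paper\\ \hline
\multicolumn{2}{|c|}{Randomized trees}\\ \hline
$\tilde O(d\log n)$, bounded error \cite{HKLM} & \\
$d^{1+o(1)}\log n$, zero error \cite{HKLM} & \\
$O(d\log d\cdot\log(2n/d))$, zero error, this paper &
$O(\log N\cdot\log^2d)$, zero error, this paper\\ \hline
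\end{tabular}
\caption{Number of queries for point location.}\label{tab}
\end{table}

Our approach is related to the rescaling framework of Dadush, V\'egh and Zambelli
\cite{DVZ} for conic feasibility. They enclose the solutions in an ellipsoid
and shrink its volume by rescalings. In their maximum support algorithms, the
width of the ellipsoid along a column decides whether the column can be
removed, and the work is amortized over the removals. We also rescale and amortize,
but measure widths with a parallelepiped. The benefit is that, once $d$
signs are known, \emph{the width along any vector is a known linear function of
$x$}. A single query can then certify that many coordinates are small at once.
This takes the place of the random queries in \cite{HKLM}.

We borrow several ideas. The loop that samples and then infers a constant
fraction of $H$ comes from \cite{Meiser,KLMZ}. Searching for a gap between
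scales, and paying for $k$ large coordinates with a $k/d$ fraction of $H$,
follows \cite{HKLM}. The basis we look for is a barycentric spanner \cite{AK}
of vectors whose lengths are unknown. Its use in Section~\ref{sec:halve} is a
sample compression argument \cite{LW}. The dense sets in
Section~\ref{sec:amort} are analogous to the strong components of \cite{BK}.

\medskip
Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:routines}
gives two elementary search routines. Section~\ref{sec:rescale} shows how to
fit a parallelepiped to a small set of vectors. Section~\ref{sec:peel} uses a
parallelepiped to classify a large set of vectors. The two are combined in
Section~\ref{sec:locate}.

\subsection{Notation and preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $\rk(X)$ is the dimension of $\spn(X)$. We
assume that the vectors in $H$ are nonzero and pairwise non-parallel, and that
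they span $\R^d$ with $d\ge2$. This loses nothing: we can drop repeated
hyperplanes and work in $\spn(H)$, and rank one needs one query. In our
algorithms, all arbitrary choices are made by rules fixed in advance.

A \emph{comparison} is a query of the form ``is $\ip qx\ge0$?''. A \emph{form}
is a linear function of $x$ with known coefficients, so one comparison decides
which of two forms is larger. We call $x$ \emph{generic} if $\ip hx\ne0$ for all
$h\in H$. The next two lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:generic}
Suppose that an algorithm draws its comparisons from a finite set, and solves
\eqref{eq:PL} for every generic $x$ with at most $T$ comparisons. Then
\eqref{eq:PL} can be solved for every $x$ with at most $2T$ queries. The same
holds for the expected number of queries of zero-error algorithms.
\end{lemma}

\begin{lemma}\label{lem:count}
$N\ge2^d$ and $\beta\le d!\,N^2$.
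\end{lemma}

From now on $x$ is generic. To \emph{orient} a vector $s\in H$ means to query it
and to replace it by $-s$ if necessary, so that
\[y_s:=\ip sx>0 .\]
The number $y_s$ remains unknown, but it is a form.

\paragraph{Widths}
Let $B$ be an oriented basis, and write $h=\sum_{b\in B}c_{bh}b$ for
$h\in\R^d$. The coefficients $c_{bh}$ are known. The point $x$ is a vertex of
the parallelepiped
\[P_B:=\{u\in\R^d:\ |\ip bu|\le y_b\ \ \forall b\in B\},\]
whose volume is $2^d\prod_{b\in B}y_b/|\det B|$. The \emph{width} of $P_B$ along
$h$ is
\[w_B(h):=\max_{u\in P_B}\ip hu=\sum_{b\in B}|c_{bh}|\,y_b .\]
Thus $w_B(h)$ is a form, and $|\ip hx|\le w_B(h)$. Throughout, we let
\[R:=7d .\]
We say that $h$ \emph{cancels} in $B$ if $|\ip hx|<w_B(h)/R$.

\subsection{Elementary search routines}\label{sec:routines}

\paragraph{Finding a heavy term}
Let $z_1,\dots,z_k$ be forms with nonnegative values. The routine
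\textsc{Heavy} splits them into two groups whose sizes differ by at most one,
compares the two sums, and continues with the group that has the larger sum.
After at most $\lceil\log k\rceil$ comparisons, it returns an index $i$ with
\begin{equation}\label{eq:heavy}
z_i\ \ge\ \frac1{2k}\sum_{j=1}^kz_j .
\end{equation}

\paragraph{Measuring a ratio}
Let $z,z'$ be forms with positive values, and let $0<\eta\le1$. Suppose that we
know numbers $\alpha,\alpha'>0$ with $\alpha\le z/z'\le\alpha'$. The routine
\textsc{Ratio}$(z,z',\eta)$ performs a binary search over the grid
$\alpha(1+\eta)^i$, $i\ge0$. It returns $\gamma$ with
$\gamma\le z/z'\le(1+\eta)\gamma$, and the number of comparisons is
\begin{equation}\label{eq:ratio}
O\left(\log\left(2+\eta^{-1}\log(\alpha'/\alpha)\right)\right).
\end{equation}
In particular, exponentially long intervals cause no difficulty. However,
\textsc{Ratio} cannot be used without bounds $\alpha,\alpha'$, and the ratios
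between the numbers $y_s$ are arbitrary. Both algorithms below must therefore
decide which ratios to measure.

\section{The Rescaling Algorithm}\label{sec:rescale}

Given a set $S$ of $M$ oriented vectors spanning $\R^d$,
Algorithm~\ref{alg:rescale} finds a basis in $S$ in which no vector of $S$
cancels. For the current basis $B$, let $A$ be the $B\times S$ matrix with
entries
\[A_{bs}:=c_{bs}\,y_b/y_s .\]
Its column $A_s$ holds the coordinates of $s/y_s$ in the basis
$\{b/y_b:b\in B\}$, and $\|A_s\|_1=w_B(s)/y_s$. Our goal is thus
$\|A_s\|_1\le R$ for all $s\in S$.

Exchanging $b$ for $s$ is a rank-one rescaling that divides the volume of $P_B$
by $|A_{bs}|$. A basis of minimum volume would meet the goal, but we cannot
compute volumes, as $y$ is unknown. We proceed in three phases. The first makes
one pass of exchanges, after which the entries of $A$ are at most exponential
in $M$. The second groups $S$ into \emph{clusters}. Within a cluster we obtain
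estimates $\hat y_s$ that are correct up to a common factor and a small error,
and the entries of $A$ between clusters are small. The third phase minimizes
the estimated volume and makes no queries.

\begin{algorithm}[htb]
\caption{\textsc{Rescale}$(S)$}\label{alg:rescale}
\begin{algorithmic}[1]
\Require A set $S$ of $M$ oriented vectors spanning $\R^d$.
\Ensure A basis $B'\subseteq S$ in which no vector of $S$ cancels.
\State Let $B\subseteq S$ be any basis. \Comment{Phase 1}
\For{$s\in S$}
  \If{$w_B(s)>2d\,y_s$}
    \State $b:=\textsc{Heavy}(|c_{bs}|y_b:\ b\in B)$;\quad $B:=(B\sm\{b\})\cup\{s\}$.
  \EndIf
\EndFor
\State Make each $s\in S$ an open cluster, and set $\hat y_s:=1$. \Comment{Phase 2}
\While{there is an open cluster $C$}
  \State Pick $r\in C$, and set
  $\kappa_b:=\sum_{s\in C}|c_{bs}|\,\hat y_r/\hat y_s$ for $b\in B\sm C$.
  \If{$\sum_{b\in B\sm C}\kappa_by_b\le y_r/(18d)$} close $C$.
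  \Else
    \State $b:=\textsc{Heavy}(\kappa_by_b:\ b\in B\sm C)$;\quad
    $\gamma:=\textsc{Ratio}(y_b,y_r,1/M)$.\label{l:ratio}
    \State Multiply $\hat y$ on the cluster $C'\ni b$ by a common factor so that
    $\hat y_b=\gamma\hat y_r$.
    \State Replace $C$ and $C'$ by the open cluster $C\cup C'$.
  \EndIf
\EndWhile
\State Set $\hat A_{bs}:=c_{bs}\hat y_b/\hat y_s$ if $b,s$ share a cluster, and
$\hat A_{bs}:=0$ otherwise. \Comment{Phase 3}
\State\Return a set $B'\subseteq S$ of $d$ columns that maximizes $|\det\hat A_{B'}|$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:rescale}
Algorithm~\ref{alg:rescale} makes $O(M\log M)$ comparisons. It returns a basis
$B'\subseteq S$ with $w_{B'}(s)\le R\,y_s$ for every $s\in S$.
\end{theorem}

\subsection{Analysis}

\begin{lemma}\label{lem:phase1}
Phase 1 makes $O(M\log d)$ comparisons. At its end, $\|A_s\|_1\le(2d)^M$ for all
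$s\in S$.
\end{lemma}
\begin{proof}
Each $s$ costs one comparison and at most one call to \textsc{Heavy}. Suppose
that $b$ is exchanged for $s$. Then $\|A_s\|_1>2d$, and \eqref{eq:heavy} gives
$|A_{bs}|\ge\|A_s\|_1/(2d)>1$. In particular, the new set is a basis. Let $a$
and $a'$ be any column of $A$ before and after the exchange. We have
$a'_s=a_b/A_{bs}$, and $a'_{b'}=a_{b'}-A_{b's}a_b/A_{bs}$ for $b'\in B\sm\{b\}$.
Therefore
\[
\|a'\|_1\le\|a\|_1-|a_b|+|a_b|\,\frac{1+\|A_s\|_1-|A_{bs}|}{|A_{bs}|}
\le\|a\|_1+(2d-1)|a_b|\le2d\,\|a\|_1 .
\]
Each column has norm at most $2d$ just after its own turn, and at most $M-1$
exchanges follow.
\end{proof}

The basis $B$ and the matrix $A$ do not change after Phase 1. Let
$\varphi_s:=\hat y_s/y_s$.

\begin{lemma}\label{lem:phase2}
Phase 2 makes $O(M\log M)$ comparisons. At its end, every cluster $C$ satisfies
\begin{enumerate}[(i)]
\item $\varphi_s\le3\varphi_{s'}$ for all $s,s'\in C$;
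\item $\sum_{s\in C}\sum_{b\in B\sm C}|A_{bs}|\le1/(6d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show by induction that
\[\varphi_s/\varphi_{s'}\le(1+1/M)^{|C|-1}<3\qquad\text{for all }s,s'\in C\]
holds for every cluster at all times. It is true for singletons. Consider an
iteration with cluster $C$. For $b\in B\sm C$ we have
\begin{equation}\label{eq:kappa}
\frac{\kappa_by_b}{y_r}=\sum_{s\in C}|A_{bs}|\,\frac{\varphi_r}{\varphi_s},
\end{equation}
which is within a factor $3$ of $\sum_{s\in C}|A_{bs}|$. If $C$ is closed in this
iteration, then (ii) follows. Property (ii) depends only on $C$, so it persists
as long as $C$ remains a cluster.

Otherwise, \eqref{eq:heavy}, \eqref{eq:kappa} and Lemma~\ref{lem:phase1} show
that the index $b$ in line~\ref{l:ratio} satisfies
\[\frac1{36d^2}\le\frac{\kappa_by_b}{y_r}\le3M(2d)^M .\]
Since $\kappa_b$ is known, these are the bounds on $y_b/y_r$ that \textsc{Ratio}
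needs. By \eqref{eq:ratio} and $d\le M$, the call costs $O(\log M)$ comparisons.
After the update, $1\le\varphi_r/\varphi_b\le1+1/M$. For $s\in C$ and $s'\in C'$,
write
\[\frac{\varphi_s}{\varphi_{s'}}=\frac{\varphi_s}{\varphi_r}\cdot
\frac{\varphi_r}{\varphi_b}\cdot\frac{\varphi_b}{\varphi_{s'}} .\]
This ratio and its inverse are at most $(1+1/M)^{(|C|-1)+1+(|C'|-1)}$, which
completes the induction and proves (i).

There are at most $M-1$ merges. Hence at most $2M-1$ clusters are ever created,
and each is processed at most once, at a cost of $O(\log M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rescale}]
The number of comparisons follows from the two lemmas. For a matrix, let
$\|\cdot\|$ be the largest $1$-norm of a column; this norm is submultiplicative.
Write $A=A^0+E$, where $A^0$ keeps the entries $A_{bs}$ for which $b$ and $s$
share a cluster. By Lemma~\ref{lem:phase2}(ii), $\|E\|\le1/(6d)$. Moreover,
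$\hat A_{bs}=\varphi_bA^0_{bs}/\varphi_s$.

The columns of $\hat A$ indexed by $B$ form the identity matrix, so $\hat A_{B'}$
is nonsingular. By Cramer's rule and the choice of $B'$, all entries of
$\hat G:=\hat A_{B'}^{-1}\hat A$ have absolute value at most $1$. The matrix
$\hat A$ is block diagonal with respect to the clusters. Its nonsingular
submatrix $\hat A_{B'}$ therefore has square blocks, and $\hat G$ is block
diagonal as well.

The matrix $G:=(A^0_{B'})^{-1}A^0$ has entries
$G_{bs}=\hat G_{bs}\varphi_s/\varphi_b$ for $b\in B'$, $s\in S$. By
Lemma~\ref{lem:phase2}(i), they have absolute value at most $3$, so
$\|G\|\le3d$. The columns of $G$ indexed by $B$ form $(A^0_{B'})^{-1}$. Hence
$F:=(A^0_{B'})^{-1}E$ satisfies $\|F\|\le3d/(6d)=1/2$.

It follows that $A_{B'}=A^0_{B'}(I+F_{B'})$ is nonsingular, so $B'$ is a basis.
The coordinates of the vectors $s/y_s$ in the basis $\{b/y_b:b\in B'\}$ are the
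columns of
\[A_{B'}^{-1}A=(I+F_{B'})^{-1}(G+F).\]
The norm of this matrix is at most $2(3d+1/2)\le R$, as required.
\end{proof}

\section{The Peeling Algorithm}\label{sec:peel}

Let $B=\{b_1,\dots,b_d\}$ be an oriented basis, and let $X$ be a set of at least
$4d$ nonzero vectors. We write $y_j$ and $c_{jh}$ for $y_{b_j}$ and $c_{b_jh}$.
For most $h\in X$, Algorithm~\ref{alg:peel} either finds $\sign\ip hx$ or
certifies that $h$ cancels in $B$. Its cost does not depend on $|X|$.

Each iteration rescales the coordinates so that every coordinate is the largest
one for $t\approx|X|/(4d)$ of the remaining vectors. It then finds the
coordinates in which the rescaled $x$ is large, and removes the vectors that
belong to them. The rescaling is given by the following lemma, a version of
Egerv\'ary's duality for the assignment problem \cite{Egervary}.

\begin{lemma}\label{lem:balance}
Let $t\ge1$ be an integer, and let $U$ be a set of at least $td$ nonzero
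vectors. There are a nonempty set $J\subseteq\{1,\dots,d\}$, numbers
$\omega_j>0$ for $j\in J$, and disjoint sets $U_i\subseteq U$ of size $t$ for
$i\in J$, such that every $h\in U_i$ satisfies
\[c_{jh}=0\quad\forall j\notin J,\qquad
|c_{jh}|\,\omega_j\le|c_{ih}|\,\omega_i\quad\forall j\in J .\]
\end{lemma}

We use the parameters
\[\eta:=\frac1{8R},\qquad\rho:=32dR .\]

\begin{algorithm}[htb]
\caption{\textsc{Peel}$(X,B)$}\label{alg:peel}
\begin{algorithmic}[1]
\Require A set $X$ of at least $4d$ nonzero vectors, and an oriented basis $B$.
\Ensure A partition $X=D\cup Z\cup U$, and the signs on $D$.
\State Set $t:=\lfloor|X|/(4d)\rfloor$, $U:=X$, $D:=\emptyset$, $Z:=\emptyset$.
\While{$|U|\ge td$}
  \State {\bf rescale:} take $J,\omega,(U_i)$ from Lemma~\ref{lem:balance}, and
  let $z_j:=y_j/\omega_j$ for $j\in J$.
  \State Define $j_1,j_2,\dots$ by
  $j_k:=\textsc{Heavy}(z_j:\ j\in J\sm\{j_1,\dots,j_{k-1}\})$.
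  \State Let $\sigma_k:=\sum_{j\in J\sm\{j_1,\dots,j_k\}}z_j$ and
  $k_\ell:=\min\{k:\sigma_k\le\rho^{-\ell}\sigma_0\}$.
  \State Generate $j_1,j_2,\dots$ only until the least $\ell\ge1$ with
  $k_{\ell+1}\le2k_\ell$ is found.\label{l:gap}
  \State Set $L:=\{j_1,\dots,j_{k_\ell}\}$ and $L^+:=\{j_1,\dots,j_{k_{\ell+1}}\}$.
  \State Set $\hat z_j:=\textsc{Ratio}(z_j,\sigma_0,\eta)$ for $j\in L^+$.
  \For{$i\in L$ and $h\in U_i$}
    \State Set $e:=\sum_{j\in L^+}c_{jh}\omega_j\hat z_j$ and
    $\hat w:=\sum_{j\in L^+}|c_{jh}|\omega_j\hat z_j$.
    \If{$|e|>\hat w/(4R)$} move $h$ from $U$ to $D$, with sign $\sign(e)$.
    \Else{} move $h$ from $U$ to $Z$.
    \EndIf
  \EndFor
\EndWhile
\State\Return $(D,Z,U)$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:peel}
Algorithm~\ref{alg:peel} makes $O(d\log d)$ comparisons. The signs that it
reports on $D$ are correct, every vector of $Z$ cancels in $B$, and
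$|U|<|X|/4$.
\end{theorem}

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Let $U(J)$ be the set of vectors in $U$ whose coordinates vanish outside $J$.
Choose an inclusion-wise minimal nonempty $J$ with $|U(J)|\ge t|J|$; the full
index set shows that one exists. For nonempty $I\subseteq J$ we have
$|U(J\sm I)|\le t|J\sm I|$. This follows from minimality if $I\ne J$, and from
$U(\emptyset)=\emptyset$ if $I=J$. Hence at least $t|I|$ vectors of $U(J)$ have a
nonzero coordinate in $I$. By Hall's theorem, there are disjoint sets
$U_i\subseteq U(J)$ of size $t$ with $c_{ih}\ne0$ for all $h\in U_i$. Among all
such families, take one that maximizes $\prod_{i\in J}\prod_{h\in U_i}|c_{ih}|$.

For distinct $i,j\in J$, give the arc $(i,j)$ the gain
$g_{ij}:=\max_{h\in U_i}|c_{jh}/c_{ih}|$. On every directed cycle, the product of
the gains is at most $1$. Otherwise, moving a maximizing vector from $U_i$ to
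$U_j$ for each arc $(i,j)$ of the cycle would give a better family. Thus we can
define $\omega_i$ as the largest product of gains along a walk starting at $i$,
where the empty walk has product $1$. Then $\omega_i\ge1$ and
$\omega_i\ge g_{ij}\omega_j$, which is the required inequality.
\end{proof}

\begin{lemma}\label{lem:gap}
In every iteration, $|L|\ge1$ and
\[
z_i>\frac{\rho^{-\ell}\sigma_0}{2d}\quad\forall i\in L,\qquad
\sum_{j\in J\sm L^+}z_j\le\rho^{-\ell-1}\sigma_0 .
\]
The iteration makes $O(|L|\log d)$ comparisons.
\end{lemma}
\begin{proof}
Since $\sigma_0>0=\sigma_{|J|}$, we have $1\le k_1\le k_2\le\dots\le|J|$. Hence
the index $\ell$ in line~\ref{l:gap} exists. By its minimality,
$2^{\ell-1}\le k_\ell\le d$, so $\ell\le1+\log d$ and $\ell\le k_\ell$.

By \eqref{eq:heavy}, $z_{j_k}\ge\sigma_{k-1}/(2d)$. If $k\le k_\ell$, then
$\sigma_{k-1}>\rho^{-\ell}\sigma_0$, which gives the first inequality. The second
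is the definition of $k_{\ell+1}$.

Line~\ref{l:gap} needs $k_{\ell+1}\le2|L|$ calls to \textsc{Heavy}. It also needs
at most $k_{\ell+1}+\ell+1$ comparisons of the form
$\sigma_k\le\rho^{-\ell'}\sigma_0$, since each of them advances either $k$ or
$\ell'$. The argument for $L$ also shows that
\[\rho^{-\ell-1}/(2d)<z_j/\sigma_0\le1\qquad\forall j\in L^+.\]
These are the bounds needed by \textsc{Ratio}. The logarithm of their quotient
is $O(\log^2d)$. By \eqref{eq:ratio}, each of the $|L^+|\le2|L|$ calls costs
$O(\log d)$ comparisons.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peel}]
Consider $i\in L$ and $h\in U_i$, and let $a_j:=c_{jh}\omega_j$. By
Lemma~\ref{lem:balance},
\[\ip hx=\sum_{j\in J}a_jz_j,\qquad w_B(h)=\sum_{j\in J}|a_j|z_j,\qquad
|a_j|\le|a_i|\quad\forall j\in J .\]
For $j\in L^+$ we have $\hat z_j\le z_j/\sigma_0\le(1+\eta)\hat z_j$. This gives
$\sigma_0\hat w\le w_B(h)$. By Lemma~\ref{lem:gap}, it also gives
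$\hat w\ge|a_i|\hat z_i\ge|a_i|\rho^{-\ell}/(4d)$. Bounding the terms inside and
outside $L^+$ separately, we obtain
\[
\left|\frac{\ip hx}{\sigma_0}-e\right|\le\eta\hat w+|a_i|\rho^{-\ell-1}
\le\left(\eta+\frac{4d}\rho\right)\hat w=\frac{\hat w}{4R}.
\]
If $|e|>\hat w/(4R)$, then $\ip hx$ has the sign of $e$. Otherwise,
$|\ip hx|\le\sigma_0\hat w/(2R)<w_B(h)/R$, so $h$ cancels.

An iteration removes $t|L|$ vectors from $U$, and $t\ge|X|/(8d)$. Thus the sizes
$|L|$ sum to at most $8d$ over all iterations, and Lemma~\ref{lem:gap} gives the
bound $O(d\log d)$. At termination, $|U|<td\le|X|/4$.
\end{proof}

\section{Point location algorithms}\label{sec:locate}

We first combine the two algorithms to find half of the signs. Repeating this
step already gives the worst-case bound. We then show that applying it to
suitably chosen subsets gives the bound in terms of $\beta$.

\subsection{The Halving Algorithm}\label{sec:halve}

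Let $X\subseteq H$ have rank $k$ and $|X|\ge4k$. Note that $k\ge2$, because $H$
has no parallel vectors. We identify $\spn(X)$ with $\R^k$, and use the previous
sections with $k$ in place of $d$. Fix a basis $B_0\subseteq X$ of $\spn(X)$.
For a list $s_1,\dots,s_m$ of elements of $X$, a \emph{trial} consists of the
following steps.
\begin{enumerate}
\item Orient the vectors of $S:=B_0\cup\{s_1,\dots,s_m\}$.
\item Compute $B:=\textsc{Rescale}(S)$.
\item Compute $(D,Z,U):=\textsc{Peel}(X,B)$.
\end{enumerate}
The trial is \emph{successful} if $|D|\ge|X|/2$. For $m\ge k$, it makes
$O(m\log m)$ comparisons.

\begin{theorem}\label{thm:halve}
\begin{enumerate}[(i)]
\item There is a list of length $m=O(k\log k)$ for which the trial is successful
for every generic $x$.
\item For each generic $x$, a trial with $m=20k$ independent uniform elements of
$X$ is successful with probability at least $1/2$.
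\end{enumerate}
Consequently, the signs of at least half of $X$ can be found deterministically
with $O(k\log^2k)$ comparisons, or without error with $O(k\log k)$ expected
comparisons.
\end{theorem}

The reason for (i) is that \textsc{Peel} is itself a shallow decision tree, so
it has few possible outputs.

\begin{proof}
No vector of $S$ cancels in $B$, by Theorem~\ref{thm:rescale}, and every vector
of $Z$ does, by Theorem~\ref{thm:peel}. Cancelling is not affected by
orientation, so $Z$ contains none of $s_1,\dots,s_m$. Since $|U|<|X|/4$, an
unsuccessful trial has $|Z|>|X|/4$.

{\bf (i)} For a basis $B\subseteq X$, let $\mathcal Z(B)$ be the family of all
sets $Z$ that can result from orienting $B$ and running $\textsc{Peel}(X,B)$, as
$x$ ranges over the generic points. This is a deterministic procedure with at
most $p=O(k\log k)$ comparisons. Hence $|\mathcal Z(B)|\le2^p$.

Draw $s_1,\dots,s_m$ independently and uniformly from $X$, and append them to
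$B_0$ to get a list with $k+m$ positions. Call a set $I$ of $k$ positions
\emph{bad} if its entries form a basis $B$, and some $Z\in\mathcal Z(B)$ with
$|Z|>|X|/4$ contains none of the $s_i$ at positions outside $I$. If the trial
fails for some $x$, then there is a bad set.

Fix $I$ and condition on its entries. This fixes $\mathcal Z(B)$, and leaves at
least $m-k$ independent samples. Thus $I$ is bad with probability at most
$2^p(3/4)^{m-k}$. The probability that some set is bad is at most
\begin{equation}\label{eq:union}
\binom{m+k}k2^p\left(\frac34\right)^{m-k}
\le\left(\frac{\mathrm e(m+k)}k\right)^k2^p\left(\frac34\right)^{m-k}.
\end{equation}
For $m=Kk\lceil\log k\rceil$ with a large enough absolute constant $K$, this is
less than $1$. So some list has no bad set.

{\bf (ii)} For fixed $x$, the set $Z$ is determined by $B$. We may therefore
repeat the argument with a one-element family $\mathcal Z(B)$, and omit the
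factor $2^p$ in \eqref{eq:union}. For $m=20k$ the bound becomes
$(21\mathrm e\,(3/4)^{19})^k<4^{-k}$.

The deterministic algorithm runs one trial with the list from (i). The
randomized algorithm repeats the trial in (ii) until it is successful. The signs
reported by any trial are correct.
\end{proof}

\subsection{The Amortized Point Location Algorithm}\label{sec:amort}

Halving all remaining vectors in every round can be wasteful, since most of them
may lie in a subspace of small dimension. Algorithm~\ref{alg:main} instead
halves dense subsets, and pays only for their rank. In phase $j$, we call a
nonempty set $X$ \emph{dense} if $|X|\ge2^j\rk(X)$.

\begin{algorithm}[htb]
\caption{Point Location Algorithm}\label{alg:main}
\begin{algorithmic}[1]
\Require A set $H$ of $n$ pairwise non-parallel vectors spanning $\R^d$.
\Ensure $\sign\ip hx$ for all $h\in H$.
\State Set $H':=H$.
\For{$j=\lfloor\log n\rfloor$ down to $2$}
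  \While{$H'$ has a dense subset}
    \State Choose an inclusion-wise minimal dense set $X\subseteq H'$.\label{l:dense}
    \State Find the signs of at least half of $X$ by Theorem~\ref{thm:halve}, and
    remove these vectors from $H'$.
  \EndWhile
\EndFor
\State Query every vector of $H'$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Problem \eqref{eq:PL} has a deterministic linear decision tree of depth
$O(d+\log^2d\cdot\log\beta)$. It also has a zero-error randomized algorithm with
$O(d+\log d\cdot\log\beta)$ expected queries.
\end{theorem}

The bounds $\beta\le\binom nd\le(\mathrm en/d)^d$ and Lemma~\ref{lem:count} give
the following.

\begin{corollary}\label{cor:main}
The depth in Theorem~\ref{thm:main} is $O(d\log^2d\cdot\log(2n/d))$. It is also
\[O\left((\log N+d\log d)\log^2d\right)=O\left(\log N\cdot\log^3d\right).\]
For the randomized algorithm, each bound is smaller by a factor $\log d$.
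\end{corollary}

These bounds extend to affine hyperplanes and affine queries. Replace $x$ by
$(x,1)$ and add the hyperplane $x_{d+1}=0$; this raises the dimension by one and
doubles the number of cells.

The proof of Theorem~\ref{thm:main} rests on one more lemma. Let
$X_1,\dots,X_T$ be the sets chosen in line~\ref{l:dense}.

\begin{lemma}\label{lem:amort}
In every run of Algorithm~\ref{alg:main}, $\sum_{\tau=1}^T\rk(X_\tau)\le4\log\beta$.
\end{lemma}
\begin{proof}
Let $j_\tau$ be the phase in which $X_\tau$ is chosen. Define $V_0:=\{0\}$,
$V_\tau:=\spn(X_1\cup\dots\cup X_\tau)$, and
$\delta_\tau:=\dim V_\tau-\dim V_{\tau-1}$. We prove the two inequalities
\begin{equation}\label{eq:two}
\sum_\tau\rk(X_\tau)\le4\sum_\tau j_\tau\delta_\tau\le4\log\beta .
\end{equation}

At the start of phase $j$, every $W\subseteq H'$ satisfies $|W|\le2^{j+1}\rk(W)$.
In the first phase this holds because $n<2^{j+1}$, and later it holds because
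the previous phase has ended. Apply this to the union $W$ of the sets chosen in
phase $j$. Processing $X_\tau$ removes at least $2^{j-1}\rk(X_\tau)$ vectors of
$W$, and no vector is removed twice. Therefore
\[\sum_{\tau:\,j_\tau=j}\rk(X_\tau)\le\frac{|W|}{2^{j-1}}\le4\rk(W)
\le4\sum_{\tau:\,j_\tau\ge j}\delta_\tau .\]
Summing over $j$ gives the first inequality in \eqref{eq:two}.

For the second, let $V$ be a subspace with $V_{\tau-1}\subseteq V\subseteq V_\tau$
and $a:=\dim V_\tau-\dim V\ge1$. Since $V\cup X_\tau$ spans $V_\tau$, we have
$\rk(X_\tau\cap V)\le\rk(X_\tau)-a$. In particular, $X_\tau\cap V$ is a proper
subset of $X_\tau$. By minimality,
$|X_\tau\cap V|\le2^{j_\tau}\rk(X_\tau\cap V)$, and hence
\[|X_\tau\sm V|\ge2^{j_\tau}a .\]
Now extend $V_{\tau-1}$ to $V_\tau$ by adding vectors of $X_\tau$ one at a time.
There are at least $\prod_{a=1}^{\delta_\tau}2^{j_\tau}a$ ordered ways to do so.
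Thus at least $2^{j_\tau\delta_\tau}$ subsets of $X_\tau$ of size $\delta_\tau$
span $V_\tau$ together with $V_{\tau-1}$.

Choose one such subset for each $\tau$, and add a fixed set of $d-\dim V_T$
vectors of $H$ that extends $V_T$ to $\R^d$. The result is a basis contained in
$H$. Its intersection with $V_\tau\sm V_{\tau-1}$ is the $\tau$th chosen subset,
so different choices give different bases. Hence
$\beta\ge2^{\sum_\tau j_\tau\delta_\tau}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be generic. Every set chosen in line~\ref{l:dense} has
$|X|\ge4\rk(X)$, so Theorem~\ref{thm:halve} applies to it. When the loops end,
$|H'|<4d$. By Theorem~\ref{thm:halve} and Lemma~\ref{lem:amort}, the
deterministic version makes at most
\[4d+O(\log^2d)\sum_\tau\rk(X_\tau)=O(d+\log^2d\cdot\log\beta)\]
comparisons. In the randomized version, the expected cost of step $\tau$,
conditioned on the past, is $O(\rk(X_\tau)\log d)$. Since Lemma~\ref{lem:amort}
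holds in every run, the expected total is $O(d+\log d\cdot\log\beta)$.

There are finitely many sets $X$ and lists of each length, and each trial is a
finite tree. So both versions draw their comparisons from a finite set, and
Lemma~\ref{lem:generic} extends the result to all $x$.
\end{proof}

\section{Conclusions}

For every hyperplane arrangement, the optimal depth of a deterministic linear
decision tree lies between $\log N$ and $O(\log N\cdot\log^3d)$. In particular,
randomization is not needed to solve point location with $\tilde O(d\log n)$
queries.

Two questions remain. First, we do not know whether the factors $\log d$ can be
removed, that is, whether depth $O(\log N)$ is always possible. Second, our
bounds concern queries only. The list in Theorem~\ref{thm:halve}(i) is shown to
exist by counting, and we have no efficient deterministic way to construct it.
It would be interesting to obtain $\tilde O(d\log n)$ queries with a
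deterministic algorithm that also runs in polynomial time.

\appendix
\section{Missing proof of the preliminary lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:generic}]
Fix $u\in\R^d$ with $\ip hu\ne0$ for all $h\in H$, and let
$x^\pm:=x\pm\varepsilon u$. For all sufficiently small $\varepsilon>0$, both
points are generic. Moreover, for each $q$ in $H$ or in the finite set of
comparisons, $\sign\ip q{x^\pm}$ equals $\sign\ip qx$ if the latter is nonzero,
and equals $\pm\sign\ip qu$ otherwise. Thus one query to $x$ answers a comparison
for $x^+$ or $x^-$, without knowledge of $\varepsilon$.

Run the algorithm for both points. If the two signs found for $h$ agree, then
their common value is $\sign\ip hx$. Otherwise $\ip hx=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
A basis in $H$ already defines $2^d$ cells, so $N\ge2^d$.

Fix a linear order on $H$. A \emph{circuit} is a minimal linearly dependent
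subset, and a \emph{broken circuit} is a circuit with its least element removed.
We use the following consequence of the theorems of Zaslavsky \cite{Zaslavsky}
and Whitney (see \cite{Stanley}): $N$ equals the number of subsets of $H$ that
contain no broken circuit.

A \emph{flag} is a chain $\{0\}=F_0\subset F_1\subset\dots\subset F_d=\R^d$ of
subspaces, each spanned by vectors of $H$. Following Bj\"orner \cite{Bjorner},
label it by $\lambda_i:=\min\left(H\cap(F_i\sm F_{i-1})\right)$. Then
$F_i=\spn(\lambda_1,\dots,\lambda_i)$, so the sequence of labels determines the
flag.

The set of labels contains no broken circuit. Indeed, suppose that it contains
$C\sm\{h\}$, where $C$ is a circuit with least element $h$. Let $i$ be the
largest index with $\lambda_i\in C\sm\{h\}$. The vector $h$ is a combination of
$C\sm\{h\}$ with nonzero coefficients, so $h\in F_i\sm F_{i-1}$. This gives
$\lambda_i\le h$, a contradiction. Hence there are at most $d!\,N$ flags.

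An ordered basis $(h_1,\dots,h_d)$ in $H$ defines two flags, one for each
direction of reading it. They determine the basis, since
\[\spn(h_1,\dots,h_i)\cap\spn(h_i,\dots,h_d)=\spn(h_i)\]
and $H$ has no parallel vectors. Therefore $d!\,\beta\le(d!\,N)^2$.
\end{proof}

\end{document}
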